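# Non-uniqueness of invariant measures for the 2D Navier–Stokes equations with degenerate stochastic forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the 2D Navier–Stokes equations on the torus, driven by white-in-time noise on Fourier modes of a common length. We prove that, unless this length is 1, the equation has more than one invariant measure at every sufficiently small viscosity, whatever the forced modes and their amplitudes. For such forcings this settles a conjecture of Hairer and Mattingly, previously known only for Galerkin truncations with one particular forcing. Among forcings that generate $\mathbb Z^2$, it turns their sufficient condition for ergodicity into a necessary and sufficient one, with a single explicit exception. The proof rests on an invariant cone, which supplies compactness, and on the inviscid instability of Kolmogorov flows, which supplies growth.

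## 1. Introduction

This article concerns the number of statistically stationary states of the equations
$$\partial_t u+(u\cdot\nabla)u=\nu\Delta u-\nabla p+f,\qquad \operatorname{div}u=0,$$
on the two-dimensional torus, when $f$ is white in time and excites finitely many Fourier modes. Hairer and Mattingly [HM06] proved that there is exactly one such state, for every viscosity, if the forced wave vectors generate $\mathbb Z^2$ and do not all have the same length. When their condition fails, the dynamics has a proper invariant subspace. They predicted [HM06, Remark 2.4 and §5] that this subspace is unstable for small $\nu$, so that further invariant measures appear.

Transitions of this kind have been established in finite dimensions: for a toy model in [BKP20], for the Lorenz system in [CH21], and for Lorenz 96 in [BBP25]. The closest work is that of Hairer and Stacy [HS26]. They prove non-uniqueness for Galerkin truncations of the Navier–Stokes equations forced on the circle $|k|=5$, below a viscosity threshold that may depend on the truncation. They also observe that the prediction fails for forcing on the unit circle, and they leave the untruncated equation open.

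The obstacle in infinite dimensions is that a small perturbation of the invariant subspace might escape to ever higher frequencies, and so decay although the subspace is unstable. For nondegenerate noise, such an escape is excluded for the linearised equation in [HPRY24]; see also [LLL26], [PR26]. Those results do not apply when finitely many modes are forced.

We treat the full equation for every forcing carried by one circle $|k|^2=N$. The starting point is that $N$ times the energy, minus the enstrophy, is affected neither by the nonlinearity nor by the noise. In the deterministic setting this has long been used to prove stability and to constrain attractors [Mar86], [CFM94], [TS02]. We use it to prove instability. The set where this quantity is positive is an invariant cone, and on it the logarithmic growth rate of the quantity controls the $H^1$ norm of the normalised perturbation. Escape to high frequencies would therefore itself produce growth. What remains is to exclude trapping in neutral directions, which we do without any hypoelliptic estimate.

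The main results are stated in Section 2. Section 3 reduces them to a bound for a linear equation, and Section 4 proves that bound. Section 5 describes the cases of the conjecture that remain open.

## 2. Setup and main results

Let $\mathcal H$ be the space of real square-integrable functions of mean zero on $\mathbb T^2=[-\pi,\pi]^2$. Fourier coefficients are normalised so that $\|w\|^2=\sum|w_p|^2$, and $\|w\|_s^2=\sum|p|^{2s}|w_p|^2$. The vorticity solves
$$dw=\nu\Delta w\,dt+B(w,w)\,dt+Q\,dW,\qquad B(v,w)=-(\mathcal Kv\cdot\nabla)w,\tag{2.1}$$
where $\mathcal K=\nabla^\perp\Delta^{-1}$ and $\nabla^\perp=(\partial_2,-\partial_1)$.

The noise is that of [HM06]. Put $f_k=\sin(k\cdot x)$ if $k_2>0$, or if $k_2=0<k_1$, and $f_k=\cos(k\cdot x)$ otherwise. For a finite nonempty set $\mathcal Z_0\subset\mathbb Z^2\setminus\{0\}$, let
$$QW=\sum_{k\in\mathcal Z_0}q_kf_kW_k,$$
with $q_k>0$ and independent Brownian motions $W_k$. Solutions exist, lie in $C([0,T];\mathcal H)\cap L^2(0,T;H^1)$, and depend continuously on $w_0$ for almost every noise path [KS12, Chapter 2].

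Theorem 2.1 of [HM06] states that (2.1) has a unique invariant probability measure if $\mathcal Z_0=-\mathcal Z_0$ and the following two conditions hold.

- **A1.** $\mathcal Z_0$ contains two vectors of different lengths.
- **A2.** $\mathcal Z_0$ generates the group $\mathbb Z^2$.

Suppose that A1 fails, so that $|k|^2=N$ for all $k\in\mathcal Z_0$. On $\tilde{\mathcal H}=\operatorname{span}\{f_k:k\in\mathcal Z_0\}$, equation (2.1) is then an Ornstein–Uhlenbeck process, with Gaussian invariant measure $\mu_0$. Set
$$F(w)=N\|\mathcal Kw\|^2-\|w\|^2=\sum_p\Big(\frac N{|p|^2}-1\Big)|w_p|^2 .$$
This form vanishes on $\tilde{\mathcal H}$. Our main result does not require $\mathcal Z_0$ to be symmetric.

**Theorem 2.1.** *Let $\mathcal Z_0\subset\{|k|^2=N\}$, and fix arbitrary amplitudes $q_k>0$.*

1. *If $N=1$, then $\mu_0$ is the only invariant measure of (2.1), for every $\nu>0$.*
2. *If $N>1$, there is $\nu_0>0$ such that, for every $\nu<\nu_0$, equation (2.1) has an invariant measure $\mu$ with $\mu(F>0)=1$. In particular, $\mu$ and $\mu_0$ are mutually singular.*

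Part 1 is the observation of [HS26, §3.1], a stochastic version of [Mar86]. Combining the theorem with that of [HM06] gives the following characterisation.

**Corollary 2.2.** *Let $\mathcal Z_0$ be symmetric and satisfy A2, and fix the amplitudes. Then (2.1) has a unique invariant measure for every $\nu>0$ if and only if either A1 holds or $\mathcal Z_0=\{\pm(1,0),\pm(0,1)\}$.*

Theorem 2.1 is a consequence of a more precise statement. For a subgroup $\Gamma\subset\mathbb Z^2$ containing $\mathcal Z_0$, let $\mathcal H_\Gamma$ be the invariant subspace of functions with Fourier support in $\Gamma$, and let
$$\Gamma_<=\{p\in\Gamma:0<|p|^2<N\}.$$
We call $\Gamma$ *admissible* if $\Gamma_<$ is nonempty and none of its elements is collinear with every element of $\mathcal Z_0$. We write $J_{0,t}$ for the derivative of $w_t$ with respect to $w_0$.

**Theorem 2.3.** *Let $\mathcal Z_0\subset\{|k|^2=N\}$, and let $\Gamma\supset\mathcal Z_0$ be a subgroup of $\mathbb Z^2$.*

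1. *If $\Gamma_<$ is empty, then $\mu_0$ is the only invariant measure on $\mathcal H_\Gamma$, for every $\nu>0$.*

*If $\Gamma$ is admissible, there are $\nu_0,c>0$ such that the following holds for all $\nu<\nu_0$.*

2. *For every $w_0\in\mathcal H_\Gamma$ with $F(w_0)>0$, the measures $T^{-1}\int_0^T\operatorname{Law}(w_t)\,dt$, $T\ge1$, are tight. Each of their limit points as $T\to\infty$ is an invariant measure giving full mass to $\{F>0\}$.*
3. *For every $w_0\in\tilde{\mathcal H}$ and every $\xi\in\mathcal H_\Gamma$ with $F(\xi)>0$,*
$$\liminf_{t\to\infty}\frac1t\,\mathbf E\log\|J_{0,t}\xi\|\ge c\,\nu^{-1/2}.$$

*Proof of Theorem 2.1.* For $N=1$, take $\Gamma=\mathbb Z^2$. For $N>1$, pick $k\in\mathcal Z_0$ and a unit vector $p\in\mathbb Z^2$ not collinear with $k$. Let $\Gamma$ be generated by $\mathcal Z_0$ and $p$, so that $p\in\Gamma_<$. If $\mathcal Z_0$ contains two non-collinear vectors, $\Gamma$ is admissible. Otherwise $\Gamma=\mathbb Zk+\mathbb Zp$. Its elements collinear with $k$ are integer multiples of $k$, so $\Gamma$ is again admissible. ∎

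For Kolmogorov forcing, the number of ergodic measures can be arbitrarily large.

**Corollary 2.4.** *Let $\mathcal Z_0\subset\{\pm k\}$, and let $n(k)$ be the number of $p\in\mathbb Z^2$ with $|p|<|k|$ and $|\det(k,p)|\ge|k|^2/2$. For all small $\nu$, equation (2.1) has at least $1+n(k)/4$ ergodic invariant measures. The number $n(k)$ is of order $|k|^2$ as $|k|\to\infty$.*

*Proof.* For each such $p$, the group $\Gamma=\mathbb Zk+\mathbb Zp$ is admissible. Every $x\in\Gamma_<$ satisfies $|\det(k,x)|<|k|^2$, so $x\in\pm p+\mathbb Zk$. Hence $\Gamma_<$ has at most four points, and each of them generates $\Gamma$ together with $k$.

We thus obtain at least $n(k)/4$ groups for which the sets $\Gamma_<$ are pairwise disjoint. The corresponding sets $\mathcal H_\Gamma\cap\{F>0\}$ are then pairwise disjoint, and each carries an ergodic measure by Theorem 2.3. Finally, $n(k)$ counts the lattice points in two circular caps whose area is proportional to $|k|^2$. ∎

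*Example 2.5.* The set $\mathcal Z_0=\{\pm(1,2),\pm(2,1),\pm(1,-2)\}$ satisfies A2 but not A1, so uniqueness fails for small $\nu$. By [HM06], it is restored by also forcing $\pm(1,0)$, however weakly.

*Example 2.6.* Let $\mathcal Z_0=\{\pm(2,0),\pm(0,2)\}$. The three subgroups of $\mathbb Z^2$ of index two are admissible, and any two of them intersect in $2\mathbb Z^2$. For small $\nu$ there are therefore at least four ergodic invariant measures.

## 3. A criterion for non-uniqueness

### 3.1. Preliminary definitions

Replacing $w_t$ by $\nu^{1/2}w_{t/\nu}$ turns (2.1) into
$$dw=\Delta w\,dt+R\,B(w,w)\,dt+Q\,dW,\qquad R=\nu^{-3/2}.\tag{3.1}$$
We work with (3.1) on $\mathcal H_\Gamma$ from now on. The measure $\mu_0$ is then independent of $R$.

Let $\Pi$ be the projection onto the modes with $|p|^2=N$, and let $\mathcal T=(1-\Pi)\mathcal H_\Gamma$. The operator $A=1+N\Delta^{-1}$ has symbol $\rho_p=1-N/|p|^2$. We use the same letter for a quadratic form and its polarisation, so that $F(v,w)=-\langle Av,w\rangle$. Define
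$$D(w)=\|Aw\|_1^2,\qquad \|\zeta\|_*^2=\sum_p|\rho_p|\,|\zeta_p|^2 .$$
On $\mathcal T$, the Hilbert norm $\|\cdot\|_*$ is equivalent to $\|\cdot\|$, and there is $c_0>0$, depending only on $N$, with
$$D(\zeta)\ge c_0\max\{\|\zeta\|_1^2,\|\zeta\|_*^2\}.\tag{3.2}$$
Adjoints and operator norms on $\mathcal T$ refer to $\|\cdot\|_*$.

Let $P^+$ and $P^-$ be the projections onto the modes with $|p|^2<N$ and $|p|^2>N$, and put $\Sigma=P^+-P^-$. The projection $P^+$ has finite rank, and
$$F(\zeta)=\langle\Sigma\zeta,\zeta\rangle_*=\|P^+\zeta\|_*^2-\|P^-\zeta\|_*^2 .$$

For $a\in\Pi\mathcal H_\Gamma$ we have $\mathcal Ka=-\nabla^\perp a/N$. It follows that $B(a,a)=0$ and
$$B(a,\zeta)+B(\zeta,a)=-(\mathcal Ka\cdot\nabla)A\zeta .$$
We set $L(a)\zeta=-(1-\Pi)(\mathcal Ka\cdot\nabla)A\zeta$.

**Lemma 3.1.** *For $\zeta,\zeta'\in\mathcal T\cap H^1$,*
$$F(\Delta\zeta,\zeta)=D(\zeta)-NF(\zeta),\qquad F(B(\zeta,\zeta),\zeta)=0,\qquad F(L(a)\zeta,\zeta')=-F(\zeta,L(a)\zeta').$$

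*Proof.* The first identity follows from $\Delta=\Delta A-N$. The second expresses conservation of energy and enstrophy. For the third, $F(L(a)\zeta,\zeta')=\langle(\mathcal Ka\cdot\nabla)A\zeta,A\zeta'\rangle$, and $\mathcal Ka$ is divergence free. ∎

### 3.2. The blown-up process

Since $(1-\Pi)Q=0$, the component $(1-\Pi)w_t$ solves the linear equation
$$\partial_t\zeta=\Delta\zeta+R\,\mathcal M(w_t)\zeta,\qquad \mathcal M(w)\zeta=L(\Pi w)\zeta+(1-\Pi)B\big((1-\Pi)w,\zeta\big).\tag{3.3}$$
Its well-posedness is recorded in Lemma A.1.

Suppose that $\zeta_t$ solves (3.3) and that $(1-\Pi)w_0=r\zeta_0$ for some $r\ge0$. By uniqueness, $(1-\Pi)w_t=r\zeta_t$ for all $t$. Lemma 3.1 then gives
$$\frac d{dt}F(\zeta_t)=2D(\zeta_t)-2NF(\zeta_t).\tag{3.4}$$
In particular $F(\zeta_t)\ge e^{-2Nt}F(\zeta_0)$, so the cone $\{F>0\}$ is invariant.

Consider the closed subset of $\mathcal H_\Gamma\times\mathcal T$ given by
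$$X=\{(w,\xi):F(\xi)=1,\ (1-\Pi)w=r\xi\text{ for some }r\ge0\}.$$
Note that $r^2=F(w)$. Given $(w_0,\xi_0)\in X$, solve (3.1), solve (3.3) with $\zeta_0=\xi_0$, and put $\xi_t=\zeta_t/F(\zeta_t)^{1/2}$. By Lemma A.1, $(w_t,\xi_t)$ is a Feller process on $X$. By (3.4),
$$\log F(\zeta_t)=2\int_0^t\big(D(\xi_s)-N\big)\,ds.\tag{3.5}$$

Both $X_0=\{r=0\}$ and $X_+=\{r>0\}$ are invariant. On $X_0$, the first component is the Ornstein–Uhlenbeck process $da=-Na\,dt+Q\,dW$. There $\zeta_t=\Phi_{0,t}\xi_0$, where $\Phi_{s,t}$ is the propagator of
$$\partial_t\zeta=\Delta\zeta+R\,L(a_t)\zeta.\tag{3.6}$$
Identity (3.4) holds for all solutions of (3.6).

The central estimate of the article is the following. Its proof occupies Section 4.

**Proposition 3.2.** *If $\Gamma$ is admissible, there are $c_*,R_*>0$ such that, for $R\ge R_*$, every invariant probability measure $m$ on $X_0$ satisfies $\int D(\xi)\,dm\ge c_*R$.*

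### 3.3. Proof of Theorem 2.3

The argument for part 2 follows the scheme of stochastic persistence theory; see [Ben18], [CH21].

*Part 1.* Here $F(w)=-\|(1-\Pi)w\|_*^2$, so (3.4) shows that $(1-\Pi)w_t\to0$ almost surely. Every invariant measure is therefore carried by $\Pi\mathcal H_\Gamma$. On that space the dynamics is linear, and $\mu_0$ is its only invariant measure.

*Part 2.* Take $R\ge R_*$ with $c_*R\ge2N$, and put $\xi_0=(1-\Pi)w_0/F(w_0)^{1/2}$. Itô's formula gives
$$\mathbf E\|w_T\|^2+2\int_0^T\mathbf E\|w_t\|_1^2\,dt=\|w_0\|^2+T\operatorname{tr}QQ^* .$$
We have $F(w_0)F(\zeta_T)=F(w_T)\le N\|w_T\|^2$. Hence (3.5) and Jensen's inequality yield
$$\limsup_{T\to\infty}\frac1T\int_0^T\mathbf E\,D(\xi_t)\,dt\le N .$$
By (3.2) and the compactness of $H^1\subset L^2$, the time-averaged laws of $(w_t,\xi_t)$ are tight. Any limit point $m$ is invariant, and $\int(D(\xi)-N)\,dm\le0$ by lower semicontinuity.

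The restrictions $m_0$ and $m_+$ of $m$ to $X_0$ and $X_+$ are invariant. If $m_+\ne0$, then under its normalisation $\log F(w_1)$ and $\log F(w_0)$ have the same law. Their difference is integrable by (3.5), and so has mean zero, as one sees by truncating both variables. Thus $\int(D(\xi)-N)\,dm_+=0$.

It follows that $\int(D(\xi)-N)\,dm_0\le0$, and Proposition 3.2 forces $m_0=0$. Taking the first marginal of $m$ proves the claim.

*Part 3.* Normalise $F(\xi)=1$. Since $w_0\in\tilde{\mathcal H}$, we have $(1-\Pi)J_{0,t}\xi=\Phi_{0,t}(1-\Pi)\xi$. Start the blown-up process at $(w_0,(1-\Pi)\xi)\in X_0$. Then
$$\liminf_{T\to\infty}\frac1T\int_0^T\mathbf E\,D(\xi_t)\,dt\ge c_*R,$$
since otherwise the same compactness argument would produce an invariant measure violating Proposition 3.2. By (3.5), the growth rate of $\mathbf E\log\|J_{0,t}\xi\|$ is at least $c_*R-N\ge c_*R/2$. Returning to the original time multiplies this rate by $\nu$. ∎

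## 4. Instability of the Ornstein–Uhlenbeck state

Throughout this section $\Gamma$ is admissible. Constants may depend on $\mathcal Z_0$, $\Gamma$ and the amplitudes, but not on $R$ or $m$.

### 4.1. Motivating discussion

The process $a_t$ spends a fixed fraction of its time near each Kolmogorov flow $f_k$. During those periods, some solutions of (3.6) grow at a rate of order $R$. We prove this in Section 4.2.

The measure $m$ might nevertheless avoid the growing solutions. Indeed, if $k$ is not primitive in $\Gamma$, the cone contains vectors annihilated by $L(f_k)$. We show in Section 4.3 that the noise forces the vectors charged by $m$ to span a fixed subspace, which contains growing vectors. In Section 4.4, a determinant converts these bursts of growth into a lower bound on $\int D\,dm$.

### 4.2. Kolmogorov flows

Fix $k\in\mathcal Z_0$ and write $L=L(f_k)$. Split $\mathcal T=\mathcal T^{\rm c}\oplus\mathcal T^{\rm n}$ into the modes that are collinear with $k$ and those that are not.

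Write $f_k=\sin y$, where $y=k\cdot x$ or $y=k\cdot x+\pi/2$. Then
$$L\zeta=N^{-1}(1-\Pi)\big(\cos y\,(k^\perp\cdot\nabla)A\zeta\big),\qquad k^\perp=(k_2,-k_1).$$
So $L$ vanishes on $\mathcal T^{\rm c}$, takes values in $\mathcal T^{\rm n}$, and couples a mode $p$ only to $p\pm k$.

For $p\in\Gamma$ not collinear with $k$, we call *chain* the part of the complexification of $\mathcal T$ with Fourier support in $p+\mathbb Zk$. On a chain, $L$ is bounded and $L^*=-\Sigma L\Sigma$.

The spectrum of $L$ has been studied extensively; see [MS61], [LLS04], [DM21]. We need only the following fact, whose proof uses the classical substitution of Howard [How61].

**Lemma 4.1.** *On a chain, $L$ has no eigenvalue in $i\mathbb R$.*

*Proof.* On the chain through $p$, the operator $k^\perp\cdot\nabla$ is multiplication by the nonzero constant $i\,k^\perp\cdot p$. We must therefore show that
$$(1-\Pi)(\cos y\,A\zeta)=\lambda\zeta,\qquad\lambda\in\mathbb R,$$
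implies $\zeta=0$.

*Case $|\lambda|<1$.* Write $A\zeta=e^{ip\cdot x}\sum_n\eta_ne^{iny}$ and $\rho_n=\rho_{p+nk}$. Then $\eta\in\ell^2$. We have $\eta_n=0$ if $\rho_n=0$, and otherwise
$$\eta_{n+1}+\eta_{n-1}=2\lambda\rho_n^{-1}\eta_n .$$
Since $\rho_n=1+O(n^{-2})$, the transfer matrices are summable perturbations of a fixed matrix conjugate to a rotation. A solution that tends to zero as $|n|\to\infty$ must therefore vanish for large $|n|$.

The recursion propagates these zeros inwards from both sides, until it meets an index with $\rho_n=0$. The line $p+\mathbb Rk$ misses the origin, so any chord it cuts from the circle of radius $|k|$ is shorter than $2|k|$. Two such indices are thus adjacent, and $\eta=0$.

*Case $|\lambda|\ge1$.* After a shift of $y$ by $\pi$, we may assume $\lambda\ge1$. The function $\tilde\zeta=\zeta+\lambda^{-1}\Pi(\cos y\,A\zeta)$ satisfies $\cos y\,A\tilde\zeta=\lambda\tilde\zeta$. Write
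$$\tilde\zeta=e^{ip\cdot x}g(y),\qquad -N\Delta^{-1}\tilde\zeta=e^{ip\cdot x}\psi(y).$$
Then $g=(-\partial^2+\alpha^2)\psi$, where $\partial=\frac d{dy}+i\,p\cdot k/N$ and $\alpha=|k^\perp\cdot p|/N>0$.

With $h=\lambda-\cos y\ge0$, the equation reads $hg=-h''\psi$. Hence $(h''/h)|\psi|^2=-g\bar\psi$ is integrable, and
$$\int\Big(|\partial\psi|^2+\frac{h''}h|\psi|^2+\alpha^2|\psi|^2\Big)dy=0 .$$
For $\varepsilon>0$, integration by parts gives
$$\int\Big(|\partial\psi|^2+\frac{h''}{h+\varepsilon}|\psi|^2\Big)dy=\int(h+\varepsilon)^2\Big|\partial\frac{\psi}{h+\varepsilon}\Big|^2dy\ge0 .$$
Letting $\varepsilon\to0$ by dominated convergence, we find $\psi=0$, and so $\zeta=0$. ∎

We now turn this into an inequality that survives viscous perturbation. Call a symmetric bilinear form *finite* if it depends on only finitely many Fourier coefficients of its arguments.

**Lemma 4.2.** *There are a finite form $S$ on $\mathcal T^{\rm n}$ and a constant $\kappa\ge1$ such that*
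$$2S(L\zeta,\zeta)\ge\|\zeta\|_*^2+\kappa F(\zeta)\qquad\text{for all }\zeta\in\mathcal T^{\rm n}.$$

*Proof.* For $M>2|k|$, let $\mathcal T_M$ be the span of the modes of $\mathcal T^{\rm n}$ with $|p|\le M$. Let $\mathcal S_M$ be the space of forms involving only the modes with $|p|\le M-|k|$. For $S\in\mathcal S_M$, the quantity $S(L\zeta,\zeta)$ depends only on the component of $\zeta$ in $\mathcal T_M$. On the orthogonal complement of $\mathcal T_M$ we have $-F=\|\cdot\|_*^2$.

It therefore suffices to find $M$ and $S\in\mathcal S_M$ for which $2S(L\zeta,\zeta)-F(\zeta)$ is positive definite on $\mathcal T_M$. A large multiple $\kappa S$ then has the required property.

Suppose that there are no such $M$ and $S$. For each $M$, separate this affine space of quadratic forms from the open cone of positive definite forms. This gives an operator $T_M\ge0$ on $\mathcal T_M$, of trace one, such that
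$$\operatorname{tr}(T_M\Sigma)\ge0,\qquad\operatorname{tr}\big(S(LT_M+T_ML^*)\big)=0\quad\text{for all }S\in\mathcal S_M.$$
Here forms are identified with self-adjoint operators. The first relation implies $\operatorname{tr}(P^+T_M)\ge1/2$.

Along a subsequence, the matrix entries of $T_M$ converge to those of a trace-class operator $T\ge0$. It is nonzero because $P^+$ has finite rank. Each entry of $LT+TL^*$ involves finitely many entries of $T$, so all these entries vanish.

Compress $T$ to a chain on which it is nonzero, and keep the same notation. On this chain $L$ is bounded, and
$$e^{tL}Te^{tL^*}=T,\qquad e^{tL^*}\Sigma e^{tL}=\Sigma .$$
Let $Y$ be the closure of the range of $T^{1/2}$. The formula $U_tT^{1/2}v=T^{1/2}e^{tL^*}v$ defines a strongly continuous unitary group on $Y$, and $e^{tL}T^{1/2}=T^{1/2}U_{-t}$ on $Y$. Consequently $U_t$ commutes with the compact self-adjoint operator $T^{1/2}\Sigma T^{1/2}$.

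If this operator is nonzero, it has a nontrivial finite-dimensional eigenspace, which $U_t$ preserves. If it is zero, then $F$ vanishes on $T^{1/2}Y$. In that case $P^+T^{1/2}$ is injective on $Y$, so $Y$ itself is finite-dimensional.

In both cases the group $U_t$ has an eigenvector $v\in Y$. Then $T^{1/2}v\ne0$ is an eigenvector of $L$ with eigenvalue in $i\mathbb R$, which contradicts Lemma 4.1. ∎

**Lemma 4.3.** *There are $\delta,\sigma,c,R_1>0$ with the following property. If $R\ge R_1$, and $a_s\in\tilde{\mathcal H}$ satisfies $\|a_s-f_k\|\le\delta$ for $s\in[t,t+1]$, then*
$$\|P^+\Phi_{t,t+1}v\|_*\ge c\,e^{\sigma R}\|v\|_*\qquad\text{for all }v\in P^+\mathcal T^{\rm n}.$$

*Proof.* Take $S$ and $\kappa$ from Lemma 4.2, and put $\beta=1+2\kappa\|S\|$ and $\sigma=\kappa/(2\beta)$. For $\zeta=\zeta^{\rm c}+\zeta^{\rm n}$, define
$$G(\zeta)=\beta\big(F(\zeta^{\rm n})-\|\zeta^{\rm c}\|_*^2\big)+S(\zeta^{\rm n}).$$
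Then $G=\beta F+\tilde S$, where $\tilde S(\zeta)=S(\zeta^{\rm n})-2\beta\|P^+\zeta^{\rm c}\|_*^2$ is finite. By Lemma 4.2 and the choice of $\beta$,
$$2\tilde S(L\zeta,\zeta)=2S(L\zeta^{\rm n},\zeta^{\rm n})\ge\|\zeta^{\rm n}\|_*^2+\kappa F(\zeta^{\rm n})\ge2\sigma G(\zeta)+\tfrac12\|\zeta\|_*^2 .$$
Because $\tilde S$ is finite, we also have, for $b\in\tilde{\mathcal H}$,
$$|\tilde S(\Delta\zeta,\zeta)|\le C\|\zeta\|_*^2,\qquad|\tilde S(L(b)\zeta,\zeta)|\le C\|b\|\,\|\zeta\|_*^2.$$
Together with (3.4), these bounds show that, along (3.6),
$$\frac d{ds}G(\zeta_s)\ge2\sigma R\,G(\zeta_s)+\big(\tfrac12R-C\delta R-C\big)\|\zeta_s\|_*^2 .$$
The last term is nonnegative if $\delta$ is small and $R$ is large.

Now $G(v)\ge(\beta-\|S\|)\|v\|_*^2\ge\|v\|_*^2$, while $G\le C\|\cdot\|_*^2$. Hence $\|\Phi_{t,t+1}v\|_*\ge c\,e^{\sigma R}\|v\|_*$. Finally $F(\Phi_{t,t+1}v)\ge0$, so $P^+$ retains at least half of the squared norm. ∎

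Since $\mathcal Z_0$ is finite, we can choose these constants independently of $k$.

### 4.3. The subspace spanned by an invariant measure

Let $m$ be an invariant probability measure on $X_0$ with $\int D\,dm<\infty$. Its first marginal is $\mu_0$, a nondegenerate Gaussian measure on $\tilde{\mathcal H}$. Disintegrate $m=\mu_0(da)\,m_a(d\xi)$, and let $V(a)\subset\mathcal T$ be the closed linear span of $\operatorname{supp}m_a$. This is the closure of the range of $\int\xi\otimes\xi\,m_a(d\xi)$, so it depends measurably on $a$.

For a continuous path $\gamma:[0,t]\to\tilde{\mathcal H}$, let $\Phi[\gamma]$ be the time-$t$ propagator of (3.6) with $a=\gamma$. The next lemma is in the spirit of Furstenberg and Kifer [FK83].

**Lemma 4.4.** *There is a closed subspace $V$ such that $V(a)=V$ for $\mu_0$-almost every $a$. It is invariant under $P^\pm$ and under every $\Phi[\gamma]$. Moreover, for some $k\in\mathcal Z_0$, it contains a nonzero vector of $P^+\mathcal T^{\rm n}$, where $\mathcal T^{\rm n}$ is defined using $k$.*

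*Proof.* Fix $t>0$. By stationarity, $\Phi_{0,t}\xi_0\in V(a_t)$ almost surely. The law of $(a_0,a_t)$ is equivalent to $\mu_0\otimes\mu_0$. Given $(a_0,a_t)=(a,b)$, the vector $\xi_0$ has law $m_a$ and is independent of the path of the Ornstein–Uhlenbeck process. That path is a bridge, whose support consists of all continuous paths from $a$ to $b$.

By Lemma A.1, the map $(\gamma,\xi)\mapsto\Phi[\gamma]\xi$ is continuous. Hence, for almost every pair $(a,b)$,
$$\Phi[\gamma]V(a)\subset V(b)\quad\text{for every continuous }\gamma:[0,t]\to\tilde{\mathcal H}\text{ from }a\text{ to }b.\tag{4.1}$$
Apply this with $t=1/n$ and $\gamma$ affine. As $n\to\infty$, $\Phi[\gamma]$ converges strongly to the identity, again by Lemma A.1. So $V(a)\subset V(b)$ for almost every pair. By symmetry and Fubini's theorem, $V(a)$ is almost surely equal to a fixed space $V$. By continuity in $\gamma$, (4.1) now gives $\Phi[\gamma]V\subset V$ for every path.

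The choice $\gamma=0$ shows that $V$ is invariant under $e^{t\Delta}$. It is therefore invariant under the spectral projections of $\Delta$, including $P^\pm$. Next take $\gamma\equiv f_k$ and differentiate at $t=0$. This shows that $L(f_k)$ maps the trigonometric polynomials in $V$ into $V$.

Since $V$ contains a vector with $F=1$, there is a nonzero $u\in P^+V$. By admissibility, $u$ has a Fourier mode that is not collinear with some $k\in\mathcal Z_0$. With $L=L(f_k)$, Lemma 4.1 gives $Lu\ne0$. The vector $v=P^+L\Sigma Lu$ belongs to $V\cap P^+\mathcal T^{\rm n}$. It is nonzero because
$$F(v,u)=-F(\Sigma Lu,Lu)=-\|Lu\|_*^2 .\qquad∎$$

### 4.4. Proof of Proposition 3.2

By ergodic decomposition, we may assume that $m$ is ergodic and that $\Lambda=\int D\,dm$ is finite. Take $V$ and $k$ from Lemma 4.4, and let $R\ge R_1$. Put $V^\pm=P^\pm V$ and $d=\dim V^+$, so that $1\le d\le\#\Gamma_<$.

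Call a time $t$ *good* if $\|a_s-f_k\|\le\delta$ for all $s\in[t,t+1]$. For the stationary Ornstein–Uhlenbeck process, a given time is good with probability $\theta>0$. This probability does not depend on $R$.

The proof follows the evolution of a subspace on which $F$ is positive, as in the cone method of Wojtkowski [Woj85].

*Step 1: an upper bound on volume growth.* By (3.2), $\|\xi\|_*^2$ is $m$-integrable. Hence $\|\xi_n\|_*^2/n\to0$ almost surely for the stationary process. By (3.5) and Birkhoff's theorem, for $m$-almost every $(a_0,\xi)$,
$$\limsup_{n\to\infty}\frac1n\log\|\Phi_{0,n}\xi\|_*\le\Lambda-N\quad\text{almost surely.}\tag{4.2}$$

Fix $a_0$ such that $V(a_0)=V$, such that (4.2) holds for $m_{a_0}$-almost every $\xi$, and such that the good times almost surely have density $\theta$. Almost every $a_0$ has these properties. The vectors of $V$ satisfying (4.2) form a dense linear subspace of $V$. By perturbing a basis of $V^+$, we can thus find $e_1,\dots,e_d\in V$ satisfying (4.2) and spanning a $d$-dimensional space $Y_0$ on which $F$ is positive definite.

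By (3.4) and Lemma 4.4, $Y_t=\Phi_{0,t}Y_0$ is a $d$-dimensional subspace of $V$ on which $F$ is positive definite. Let $\tau_t=\sum_iD(u_i)$, where $(u_i)$ is any $F$-orthonormal basis of $Y_t$. Let $g_t$ be the Gram matrix of $F$ on the vectors $\Phi_{0,t}e_i$. Polarising (3.4) gives
$$\frac d{dt}\log\det g_t=2\tau_t-2Nd .$$
Hadamard's inequality gives $\det g_n\le\prod_i\|\Phi_{0,n}e_i\|_*^2$. By (4.2), therefore,
$$\limsup_{n\to\infty}\frac1n\int_0^n\tau_t\,dt\le d\Lambda\quad\text{almost surely.}\tag{4.3}$$

Put $h_t=\tau_t/c_0$. By (3.2), every $u\in Y_t$ satisfies
$$D(u)\le\tau_tF(u),\qquad F(u)\le\|u\|_*^2\le h_tF(u).\tag{4.4}$$
In particular, $h_t\ge1$.

*Step 2: a lower bound at good times.* Let $t$ be good, with $\tau_t$ and $\tau_{t+1}$ finite. Write $\Phi=\Phi_{t,t+1}$, and let $\Phi_\pm:V^\pm\to V^+$ be the restrictions of $P^+\Phi$. Lemmas 4.3 and 4.4 give
$$\|\Phi_+\|\ge c\,e^{\sigma R}.$$

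Suppose that $x^\pm\in V^\pm$ and $\|x^-\|_*<\|x^+\|_*$. Then $F(\Phi(x^++x^-))>0$, so $\Phi_+x^++\Phi_-x^-\ne0$. It follows that $\Phi_+$ is invertible and that $\|\Phi_+^{-1}\Phi_-\|\le1$.

The projection $P^+$ is injective on $Y_t$, so $Y_t$ is the graph of a linear map $K:V^+\to V^-$. By (4.4), $\|K\|^2\le1-1/h_t$, and hence $1-\|K\|\ge1/(2h_t)$. On $V^+$ we have
$$P^+\Phi(1+K)=\Phi_+\big(1+\Phi_+^{-1}\Phi_-K\big),$$
and the last factor has an inverse of norm at most $2h_t$.

Consequently there is a unit vector $x\in V^+$ such that $u=x+Kx\in Y_t$ satisfies
$$F(u)\le1,\qquad\|\Phi u\|_*\ge\frac{c\,e^{\sigma R}}{2h_t}.$$
Using (4.4) at time $t+1$, and then (3.4) and (4.4) on $[t,t+1]$, we obtain
$$\frac{c^2e^{2\sigma R}}{4h_t^2h_{t+1}}\le F(\Phi u)\le\exp\Big(2\int_t^{t+1}\tau_s\,ds\Big).$$
Take logarithms, and use $\log h\le h$ and $\tau_t\ge c_0$. This gives
$$\sigma R\le C\Big(\tau_t+\tau_{t+1}+\int_t^{t+1}\tau_s\,ds\Big).\tag{4.5}$$

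*Step 3: averaging.* Integrate (4.5) over the good times in $[0,n]$, divide by $n$, and let $n\to\infty$. By (4.3),
$$\theta\sigma R\le3Cd\Lambda .$$
Since $d\le\#\Gamma_<$ and $k$ ranges over a finite set, we conclude that $\Lambda\ge c_*R$, with $c_*$ independent of $R$ and $m$. ∎

*Remark 4.5.* The proof applies to every Galerkin truncation that retains a sufficiently large fixed ball of modes. Indeed, (3.4) survives truncation, and the constructions in Lemmas 4.3 and 4.4 involve only a fixed finite set of modes. The threshold $\nu_0$ can therefore be chosen independently of the truncation, a point left open in [HS26].

## 5. Discussion and conclusion

Theorem 2.1 decides the conjecture of [HM06, Remark 2.4] whenever A1 fails. It does not decide it when A1 holds and A2 fails. This leaves collinear forcings with several lengths, and forcings with several lengths that generate a proper subgroup of rank two. In both cases the noise changes $F$, and the cone is no longer invariant. In the second case, the dynamics on the invariant subspace is also nonlinear.

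How many ergodic measures live in the cone? Corollary 2.4 gives a lower bound. For a symmetric set $\mathcal Z_0$ that satisfies A2 and lies on a circle of radius greater than 1, it is natural to ask whether there is exactly one at small viscosity. Our method gives no upper bound.

## Appendix A. A priori estimates for the linear equation

In this appendix $R$ is fixed, and constants may depend on it.

**Lemma A.1.** *For $w\in C([0,T];\mathcal H_\Gamma)$ and $\zeta_0\in\mathcal T$, equation (3.3) has a unique solution in $C([0,T];\mathcal T)\cap L^2(0,T;H^1)$. The solution depends continuously on $(w,\zeta_0)$. For paths $\gamma:[0,t]\to\tilde{\mathcal H}$ with values in a fixed bounded set and $t\le1$,*
$$\|\Phi[\gamma]\zeta_0-e^{t\Delta}\zeta_0\|\le C\sqrt t\,\|\zeta_0\|.$$

*Proof.* Write both transport terms in divergence form. The bound $\|\mathcal Kw\|_{L^4}\le C\|w\|$ and Ladyzhenskaya's inequality give
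$$\|L(a)\zeta\|_{-1}\le C\|a\|\,\|\zeta\|,\qquad\|\mathcal M(w)\zeta\|_{-1}\le C\|w\|\,\|\zeta\|^{1/2}\|\zeta\|_1^{1/2}.$$
Hence
$$R\,|\langle\mathcal M(w)\zeta,\zeta\rangle|\le\tfrac12\|\zeta\|_1^2+C\|w\|^4\|\zeta\|^2 .$$
Existence and uniqueness follow by the energy method.

Let $\zeta'$ be the solution associated with a second path $w'$. Then $\zeta-\zeta'$ solves (3.3) with the source $R\mathcal M(w-w')\zeta'$. This source has norm at most $C\sup_t\|w_t-w_t'\|\,\|\zeta'\|_{L^2H^1}$ in $L^2(0,T;H^{-1})$, which proves continuity.

The last assertion follows from Duhamel's formula, the bound on $L(a)$, and $\|e^{s\Delta}v\|\le Cs^{-1/2}\|v\|_{-1}$. ∎

## References

[BBP25] J. Bedrossian, A. Blumenthal and S. Punshon-Smith, Non-uniqueness of stationary measures for stochastic systems with almost surely invariant manifolds, arXiv:2505.22903.

[Ben18] M. Benaïm, Stochastic persistence, arXiv:1806.08450.

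[BKP20] Z. Brzeźniak, T. Komorowski and S. Peszat, Ergodicity for stochastic equation of Navier–Stokes type, arXiv:2003.08764.

[CFM94] P. Constantin, C. Foias and O. P. Manley, Effects of the forcing function spectrum on the energy spectrum in 2-D turbulence, *Phys. Fluids* **6** (1994), 427–429.

[CH21] M. Coti Zelati and M. Hairer, A noise-induced transition in the Lorenz system, *Comm. Math. Phys.* **383** (2021), 2243–2274.

[DM21] H. R. Dullin and R. Marangell, An Evans function for the linearised 2D Euler equations using Hill's determinant, arXiv:2101.05920.

[FK83] H. Furstenberg and Y. Kifer, Random matrix products and measures on projective spaces, *Israel J. Math.* **46** (1983), 12–32.

[HM06] M. Hairer and J. C. Mattingly, Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing, *Ann. of Math.* **164** (2006), 993–1032.

[How61] L. N. Howard, Note on a paper of John W. Miles, *J. Fluid Mech.* **10** (1961), 509–512.

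[HPRY24] M. Hairer, S. Punshon-Smith, T. Rosati and J. Yi, Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier–Stokes equations, arXiv:2411.10419.

[HS26] M. Hairer and D. Stacy, Asymptotics of Lyapunov exponents and phase transitions for fluids with degenerate forcing, arXiv:2607.05097.

[KS12] S. Kuksin and A. Shirikyan, *Mathematics of Two-Dimensional Turbulence*, Cambridge Univ. Press, 2012.

[LLL26] Z. Lian, R. Liu and K. Lu, Unique ergodicity for the projective process of the 2D Navier–Stokes equation with nondegenerate noise, arXiv:2608.18075.

[LLS04] Y. Latushkin, Y. Li and M. Stanislavova, The spectrum of a linearized 2D Euler operator, *Stud. Appl. Math.* **112** (2004), 259–270.

[Mar86] C. Marchioro, An example of absence of turbulence for any Reynolds number, *Comm. Math. Phys.* **105** (1986), 99–106.

[MS61] L. D. Meshalkin and Ya. G. Sinai, Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid, *J. Appl. Math. Mech.* **25** (1961), 1700–1705.

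[PR26] S. Punshon-Smith and T. Rosati, Unique ergodicity of projective cocycles over the 2D stochastic Navier–Stokes equations, arXiv:2609.01697.

[TS02] C. V. Tran and T. G. Shepherd, Constraints on the spectral distribution of energy and enstrophy dissipation in forced two-dimensional turbulence, *Physica D* **165** (2002), 199–212.

[Woj85] M. Wojtkowski, Invariant families of cones and Lyapunov exponents, *Ergodic Theory Dynam. Systems* **5** (1985), 145–161.
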